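\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,tabularx}
\usepackage[hidelinks]{hyperref}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\E}{\mathbb E}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\Fund}{\mathrm{Fund}}
\newcommand{\cB}{\mathcal B}
\title{A Constant Welfare Guarantee for\\ Dominant-Strategy Combinatorial Exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Several agents own bundles of items and have independent private valuations over all bundles. With one item and two traders, a posted price secures a constant fraction of first-best welfare. For owners of many items, the best general guarantee with dominant strategies and no subsidy has been logarithmic since EC 2014. We remove the logarithm. Every exchange with submodular valuations, and every two-sided market with XOS sellers and subadditive buyers, has a dominant-strategy, ex-post individually rational, strongly budget-balanced mechanism that obtains an absolute constant fraction of first-best welfare. The mechanism uses lotteries, agents evaluate these in expectation, and the only prior information is one number per item. The constant is tiny and we do not optimize it.

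The proof replaces the sum maximized by VCG with a product, so that buyers are charged in a linear scale and sellers are paid in a logarithmic one. Deficits are covered, profile by profile, by a second auction whose random threshold makes a whole group of buyers pivotal.

If the budget need only balance in expectation, a deterministic mechanism guarantees $1/28$ in two-sided XOS markets. For subadditive sellers the logarithm is necessary, even with Bayesian incentives.
\end{abstract}

\tableofcontents

\section{Introduction}

Some agents own goods that others value more, and nobody outside will pay for the reallocation. By the theorem of Myerson and Satterthwaite \cite{ms83}, some welfare must be lost. Does the loss stay bounded as the market becomes more complex? For one item and two traders the answer is known to every digit: a posted price guarantees $0.738024\ldots$ of first-best welfare, and no larger fraction \cite{lin26,jgc26}. This paper shows that a constant fraction survives when there are any number of agents, each owning any number of different items, with submodular preferences over all of them.

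Blumrosen and Dobzinski \cite{bd14} studied the bilateral problem and the general exchange together. They obtained a constant for the first. For the second they obtained an $O(\log t)$ approximation for subadditive valuations, where $t$ is the size of the largest endowment. Colini-Baldeschi et al.\ \cite{cgk17} reached a constant with dominant strategies when each seller owns one item, and when all agents are additive. For XOS buyers and additive sellers with several items, their mechanism is only Bayesian incentive compatible. Braun and Kesselheim \cite{bk21} raised the two dominant-strategy guarantees to $1/2$. To our knowledge, no constant was known with dominant strategies even for one additive seller facing unit-demand buyers. Table~\ref{tab:results} places our results next to these.

\begin{table}[ht]
\centering\small
\begin{tabularx}{\linewidth}{@{}p{.25\linewidth}XX@{}}
\toprule
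Market & Earlier guarantee & Here\\
\midrule
Submodular exchange & $\Omega(1/\log t)$ \cite{bd14}. & A constant (Theorem A).\\
Two-sided, sellers with many items & A constant if all agents are additive; a Bayesian constant for additive sellers and XOS buyers \cite{cgk17,bk21}. & A constant for XOS sellers and subadditive buyers (Theorem A). For XOS on both sides, $1/28$ deterministically with no expected deficit (Theorem B).\\
Subadditive sellers & $\Omega(1/\log t)$ \cite{bd14}. & $O(1/\log t)$ for all Bayesian mechanisms (Theorem C).\\
\bottomrule
\end{tabularx}
\caption{Fractions of first-best welfare. Incentives are in dominant strategies unless stated otherwise.}
\label{tab:results}
\end{table}

\begin{introthm}[Constant welfare guarantee, informal]
Consider an exchange with independent submodular valuations, or a two-sided market with independent XOS sellers and subadditive buyers. Some dominant-strategy, ex-post individually rational, strongly budget-balanced mechanism obtains at least $2^{-51}$ of first-best welfare, whatever the numbers of agents and items.
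\end{introthm}

The content of the theorem is that the fraction does not depend on the market. The number itself has no practical meaning. Payments sum to zero in every realization. Truthfulness and participation hold at every profile of reports, in expectation over the mechanism's own lottery. This is weaker than the realizationwise participation required in \cite{lin26}, and weaker than the universal truthfulness of \cite{bd14}. We make no claim about running time.

Two shorter results show which requirements are responsible for the difficulty. Write $M$ for the expected welfare of the initial allocation and $\OPT$ for first-best welfare.

\begin{introthm}[Expected budget balance, informal]
In two-sided XOS markets, a deterministic dominant-strategy mechanism with no expected deficit obtains the fraction $\max\{1/28,\,1-8\sqrt{M/\OPT}\}$.
\end{introthm}

\begin{introthm}[Subadditive sellers, informal]
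With one subadditive seller of $t$ items and additive buyers, no Bayesian mechanism without expected deficit guarantees more than $O(1/\log t)$.
\end{introthm}

Thus the bound of \cite{bd14} has the right order for the class in which it was proved. In two-sided markets, the logarithm appears between XOS and subadditive \emph{sellers}.

\paragraph{Where the difficulty lies.}
There are two obvious approaches. The first buys whole endowments and then auctions them. It fails because the revenue available from buyers can be a logarithmic fraction of their value. The second posts a price for each item. It fails because a seller can \emph{steer}. Suppose a buyer wants one of $t$ items and takes his favorite among those whose reported cost is at most $1$. Start with all costs above $1$, and lower them to zero one at a time, beginning with the least preferred item. Each step moves the sale to a new item, so truthfulness forces the seller's utility up by $1$. At the end the seller must receive $t$ for selling a single item.

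\paragraph{The main idea.}
We choose the allocation that maximizes
\[
(\text{buyers' net value})\times e^{-(\text{sellers' cost})/b},
\]
take the items from the sellers, and deliver them with probability equal to the second factor. For a buyer this score is an expected value, so VCG payments make him truthful. For a seller its logarithm is linear in cost, so VCG payments in logarithms make her truthful. The gain from steering is now $b$ times a logarithm of the buyers' value, which is small enough to be financed. The rest of the proof finances it at every profile, including profiles that the priors never produce.

\section{Technical overview}

\paragraph{Reducing to a broker.}
Participation and budget balance already give welfare $M$. So we only need to act when the buyers' optimum $W$ is far above $M$, and then we only need to deliver a constant fraction of $W$. We may discard items and keep a surplus of money, since both can be handed to an agent who has been set aside.

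\paragraph{Some price level pays.}
Let $p$ be item prices that bound the sellers' expected costs. Charge buyers $m$ times these prices, and let $m$ grow geometrically. Their optimal net value starts near $W$ and eventually vanishes, so at some early step it drops noticeably. Put a clearing threshold inside that drop. Any allocation that clears it must contain expensive items, and therefore brings in revenue, whichever items the sellers withhold. We locate the drop on a random half of the buyers (Section~\ref{sec:scale}).

\paragraph{Responding to bad reports.}
The other half may report values for which the threshold is too low. Cancelling trade outright would give them a reason to lie. Instead we trade with probability $2^{-r}$, where $r$ is the number of buyers who must be deleted to make the threshold safe. One report changes this probability by at most a factor of two. We remove that last influence by discarding (Section~\ref{sec:guard}).

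\paragraph{Paying for what remains.}
A deficit can now occur only if some $r+1$ buyers hold substantial value, and it is proportional to $2^{-r}$. Each of these buyers may be too small to pay a seller alone. A threshold distributed as the maximum of $r+1$ heavy-tailed draws makes them jointly pivotal. It clears with exponentially small probability, but with a better exponent than the deficit (Section~\ref{sec:fund}).

\paragraph{Borrowed ingredients.}
Discarding part of an allocation to implement a product objective comes from the partial allocation mechanism of Cole, Gkatzelis, and Goel \cite{cgg13}, which has no money. Probabilities that decay with the distance to a good input are standard in differential privacy \cite{mt07}. Random sampling follows \cite{ghw01,dns06}, the agent set aside follows \cite{cgk17}, and Lemma~\ref{lem:thin} uses Owen's diagonal formula \cite{owen72}. Babaioff, Nisan, and Shaulker \cite{bns26} use growing trade probabilities to cover deficits for a single item. The mixed linear and logarithmic auction, the fund, and the way they offset each other are, as far as we know, new.

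\section{Model and the broker's problem}\label{sec:model}

There are $n\ge2$ agents and a finite set $I$ of items, partitioned into endowments $E_1,\dots,E_n$, some of which may be empty. The valuations $v_i:2^I\to\mathbb R_{\ge0}$ are independent and monotone, with $v_i(\emptyset)=0$. Utilities are quasilinear. Define the cost of selling and the value of buying by
\[
c_i(T)=v_i(E_i)-v_i(E_i\setminus T)\quad(T\subseteq E_i),\qquad
u_i(T)=v_i(E_i\cup T)-v_i(E_i)\quad(T\subseteq I\setminus E_i).
\]
A set function is \emph{XOS} if it is a maximum of nonnegative additive functions. We call $v_i$ \emph{admissible} if it is XOS on the subsets of $E_i$ and $u_i$ is subadditive. Every submodular valuation is admissible. In a \emph{two-sided market}, buyers have empty endowments and sellers value only their own items. There, subadditive buyers and XOS sellers are admissible.

A mechanism maps admissible reports to a lottery over partitions of $I$ and payments. It is \emph{DSIC} if a truthful report maximizes each agent's expected utility for all reports of the others. It is \emph{ex-post IR} if that expected utility is always at least $v_i(E_i)$. Both expectations are over the lottery only. It is \emph{strongly budget balanced} if the payments sum to zero in every realization. Let
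\[
M=\E\sum_iv_i(E_i),\qquad \OPT=\E\max_{(O_1,\dots,O_n)}\sum_iv_i(O_i),
\]
where the maximum is over partitions of $I$. We assume $0<M\le\OPT<\infty$, and write $\ALG$ for a mechanism's expected welfare.

For each agent choose a nonnegative additive function on $E_j$ that is at most $v_j$ on every subset and equals $v_j$ on $E_j$. It is at least $c_j$ on every subset. Let $p_e$ be the expectation of its coefficient at item $e$, and put $p(T)=\sum_{e\in T}p_e$. Then
\begin{equation}\label{eq:p}
\E\,c_j(T)\le p(T)\quad(T\subseteq E_j),\qquad p(E_j)=\E\,v_j(E_j),\qquad p(I)=M.
\end{equation}

\paragraph{The broker's problem.}
In Sections~\ref{sec:product}--\ref{sec:scale}, each agent is either a buyer $i\in\cB$ or a seller $j$, and $I$ is the union of the sellers' endowments. Buyers report $u_i$ and sellers report $c_j$. All these functions are monotone and vanish on $\emptyset$. We assume nothing else about costs. Of each buyer we assume
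\begin{equation}\label{eq:star}
\sum_{j}\bigl[u_i(T)-u_i(T\setminus E_j)\bigr]\le u_i(T)\qquad(T\subseteq I).
\end{equation}
An XOS function satisfies \eqref{eq:star}, as one sees from an additive function that attains the maximum at $T$. Subadditive functions satisfy it after a random thinning.

\begin{lemma}[thinning]\label{lem:thin}
Draw $\tau$ uniformly from $[0,1]$. Put each seller in a set $J$ independently with probability $\tau$, and let $E_J=\bigcup_{j\in J}E_j$. If $u$ is monotone and subadditive, then $\tilde u(T)=\E\,u(T\cap E_J)$ is monotone, satisfies \eqref{eq:star}, and is at least $u(T)/2$.
\end{lemma}
\begin{proof}
Monotonicity is clear. Let $\varphi(\tau)$ be the expectation of $u(T\cap E_J)$ given $\tau$. Subadditivity gives $\varphi(\tau)+\varphi(1-\tau)\ge u(T)$, so $\tilde u(T)\ge u(T)/2$. Given $\tau$, deleting $E_j$ from $T$ lowers the expectation by $\tau$ times its partial derivative in the inclusion probability of $j$. These partial derivatives sum to $\varphi'(\tau)$. Hence
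\[
\sum_j\bigl[\tilde u(T)-\tilde u(T\setminus E_j)\bigr]=\int_0^1\tau\varphi'(\tau)\,d\tau=u(T)-\tilde u(T)\le\tilde u(T).\qedhere
\]
\end{proof}

An \emph{allocation} $x=(x_i)_{i\in\cB}$ is a family of disjoint bundles, and it \emph{serves} $i$ if $x_i\ne\emptyset$. We write $V(x)=\sum_iu_i(x_i)$. For $T=\bigcup_ix_i$ we write $p(x)=p(T)$, $c_j(x)=c_j(T\cap E_j)$, and $c(x)=c(T)=\sum_jc_j(x)$. For $S\subseteq\cB$, let $W(S)$ be the maximum of $V$ over allocations serving only buyers in $S$, and put $W=W(\cB)$.

A \emph{trading rule} takes a random set of items from the sellers, delivers disjoint subsets of it to the buyers, discards the rest, and sets payments. It is \emph{truthful} if, for all reports of the others, a truthful report maximizes each agent's expected gain and makes it nonnegative. Its \emph{profit} at a profile is the expected amount collected minus the expected amount paid. It is \emph{self-financing} if its profit is nonnegative at every profile.

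\begin{thmD}[A broker who knows nothing about the buyers]
Fix nonnegative item prices $p$ and $\Lambda>0$ with $p(I)\le\Lambda$. There is a truthful, self-financing trading rule, depending only on $p$ and $\Lambda$, with the following property. For every fixed buyer profile satisfying \eqref{eq:star}, and every distribution of costs with $\E\,c(T)\le p(T)$ for all $T$, the expected value delivered to the buyers is at least
\[
2^{-28}\bigl(W-2^{46}\Lambda\bigr).
\]
\end{thmD}

\section{The product auction}\label{sec:product}

The parameters are a price multiplier $m\ge0$, a cost scale $b>0$, a threshold $\theta>0$, and a range. The range is either all allocations or those serving at most $k$ buyers. Define the net value and the score by
\[
N(x)=V(x)-m\,p(x),\qquad \Phi(x)=N(x)\,e^{-c(x)/b}.
\]
Let $x^*$ maximize $\Phi$ over the range, with a fixed rule for ties. Put $\Phi^*=\Phi(x^*)$, $N^*=N(x^*)$, and $q=e^{-c(x^*)/b}$. Let $\Phi_{-i}$ be the best score in the range without serving buyer $i$, and $\Phi_{-j}$ the best score without using items of seller $j$. Both are nonnegative, and neither depends on the report of the excluded agent.

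If $\Phi^*<\theta$, nothing happens. Otherwise the auction \emph{clears}. It takes the items of $x^*$ with certainty and delivers them with probability $q$. The transfers are
\begin{align}
\text{buyer $i$ pays}\quad& q\,u_i(x_i^*)-\Phi^*+\max\{\theta,\Phi_{-i}\},\label{eq:buyerpay}\\
\text{seller $j$ receives}\quad& c_j(x^*)+b\ln\frac{\Phi^*}{\max\{\theta,\Phi_{-j}\}}.\label{eq:sellerpay}
\end{align}

\begin{lemma}[incentives and payments]\label{lem:product}
The product auction is truthful. When it clears:
\begin{enumerate}
\item[(i)] $\Phi_{-i}\ge\Phi^*-q\,[u_i(x_i^*)-m\,p(x_i^*)]$, so buyer $i$ pays at least $q\,m\,p(x_i^*)$;
\item[(ii)] the sellers receive at most $b\,(2+\ln(N^*/\theta))$ in total.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Incentives.} Fix the other reports, and compute $\Phi$ with the agent's true type. Suppose some report of the agent makes the auction clear at $x$. By \eqref{eq:buyerpay}, a buyer then gains $\Phi(x)-\max\{\theta,\Phi_{-i}\}$. By \eqref{eq:sellerpay}, a seller gains $b\ln(\Phi(x)/\max\{\theta,\Phi_{-j}\})$. A report that does not clear gains zero. Both expressions increase with $\Phi(x)$. If $\Phi^*\ge\theta$, they are maximal and nonnegative at the truthful outcome $x^*$. If $\Phi^*<\theta$, they are negative for every $x$, and the truthful report does not clear.

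\textit{Buyers' payments.} Deleting buyer $i$'s bundle from $x^*$ lowers the net value by $u_i(x_i^*)-m\,p(x_i^*)$ and does not raise the cost. If the remaining net value is nonnegative, this proves (i). Otherwise (i) follows from $\Phi_{-i}\ge0$.

\textit{Sellers' payments.} Let $\alpha_jN^*$ be the drop in net value when the items of $E_j$ are deleted from $x^*$. Deletion does not raise the cost, so optimality and $N^*>0$ give $\alpha_j\ge0$. By \eqref{eq:star} and additivity of $p$, we have $\sum_j\alpha_j\le1$. Also $\Phi_{-j}\ge(1-\alpha_j)\Phi^*$. If $\alpha_j\le1/2$, the logarithm in \eqref{eq:sellerpay} is therefore at most $-\ln(1-\alpha_j)\le2\alpha_j$. At most one seller has $\alpha_j>1/2$, and her logarithm is at most $\ln(\Phi^*/\theta)$. The total payment is at most
\[
c(x^*)+2b+b\ln(\Phi^*/\theta)=b\,\bigl(2+\ln(N^*/\theta)\bigr).\qedhere
\]
\end{proof}

\section{A self-financing fund}\label{sec:fund}

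For $f>0$, the rule $\Fund(f)$ draws a group size $k\ge1$ with probability $\frac13(\frac34)^k$. It independently draws a level $\ell\ge0$ with probability $2^{-\ell-1}$. It sets $f_\ell=4^\ell f$ and draws a threshold $\theta$ with distribution function
\[
G_\ell(\xi)=\bigl(1-\sqrt{f_\ell/\xi}\bigr)^k\quad(\xi\ge f_\ell),\qquad G_\ell(\xi)=0\quad(\xi<f_\ell).
\]
It then runs the product auction on allocations serving at most $k$ buyers, with $m=0$ and $b=f_\ell/128$. The fund is truthful because none of these draws depends on the reports.

\begin{lemma}[profit of the fund]\label{lem:fund}
The rule $\Fund(f)$ has three properties.
\begin{enumerate}
\item[(i)] It is self-financing.
\item[(ii)] If some $x$ serves at most $k$ buyers and $V(x)e^{-128c(x)/f}\ge16zf$ with $z\ge1$, its profit is at least $2^{-k}f\sqrt z/18$.
\item[(iii)] If $u_i(I)\ge8f$ for some buyer, and costs are random with $\E\,c(I)\le f/512$, it delivers expected value at least $u_i(I)/64$.
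\end{enumerate}
\end{lemma}
\begin{proof}
Fix the reports and condition on $k$. Let $\Phi_\ell$ and $N_\ell$ be the score and the value of the allocation chosen at level $\ell$. This allocation does not depend on $\theta$. Put
\[
R_\ell=\tfrac16\,G_\ell(\Phi_\ell)\sqrt{f_\ell\Phi_\ell}.
\]
Levels with $\Phi_\ell\le f_\ell$ clear with probability zero and have $R_\ell=0$. All but finitely many levels are of this kind.

\textit{Level $\ell$ collects at least $R_\ell$.} Suppose $\Phi_\ell>f_\ell$, and put $w_i=q\,u_i(x_i^*)$. At most $k$ of the $w_i$ are nonzero, and they sum to $\Phi_\ell$. By \eqref{eq:buyerpay} and Lemma~\ref{lem:product}(i), buyer $i$ pays at least $(\theta-\Phi_\ell+w_i)_+$ whenever $\theta\le\Phi_\ell$. His expected payment is thus at least
\[
\int_0^{w_i}\bigl[G_\ell(\Phi_\ell)-G_\ell(\Phi_\ell-\xi)\bigr]\,d\xi .
\]
On $(f_\ell,\Phi_\ell]$ the derivative of $\ln G_\ell$ is at least $\gamma=k\sqrt{f_\ell}/(2\Phi_\ell^{3/2})$. Hence $G_\ell(\Phi_\ell-\xi)\le G_\ell(\Phi_\ell)e^{-\gamma\xi}$ for $\xi\ge0$. The expected payment is therefore at least $G_\ell(\Phi_\ell)h(w_i)$, where
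\[
h(w)=\int_0^w(1-e^{-\gamma\xi})\,d\xi .
\]
The function $h$ is convex with $h(0)=0$, and $h(w)\ge\gamma w^2/3$ when $\gamma w\le1/2$. Since $\gamma\Phi_\ell/k\le1/2$, Jensen's inequality gives
\[
\sum_ih(w_i)\ge k\,h(\Phi_\ell/k)\ge\frac{\gamma\Phi_\ell^2}{3k}=\frac16\sqrt{f_\ell\Phi_\ell}.
\]

\textit{Two adjacent levels pay the sellers.} Let $P_\ell$ be the expected payment to sellers at level $\ell$. Suppose $\Phi_\ell>f_\ell$, and put $y=N_\ell/\Phi_\ell\ge1$. We use Lemma~\ref{lem:product}(ii), the bound $\theta\ge f_\ell$, and the inequality $2+\ln\zeta\le2\sqrt\zeta$ at $\zeta=\Phi_\ell/f_\ell\ge1$. They give
\[
P_\ell\le G_\ell(\Phi_\ell)\frac{f_\ell}{128}\Bigl(2+\ln\frac{\Phi_\ell}{f_\ell}+\ln y\Bigr)\le\frac6{128}\,(2+\ln y)\,R_\ell .
\]
If $\ln y\le2$, then $P_\ell\le\frac{24}{128}R_\ell$. Suppose instead that $\ln y>2$. The cost scale at level $\ell+1$ is four times larger, so the same allocation has score $N_\ell y^{-1/4}=\Phi_\ell y^{3/4}>4\Phi_\ell$ there. Hence $G_{\ell+1}(\Phi_{\ell+1})\ge G_\ell(\Phi_\ell)$, and
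\[
R_{\ell+1}\ge2y^{3/8}R_\ell\ge(2+\ln y)R_\ell .
\]
The last step holds for $\ln y\ge2$ because $2e^{3/4}>4$ and $\frac34e^{3/4}>1$. In every case $P_\ell\le\frac{24}{128}R_\ell+\frac6{128}R_{\ell+1}$. Averaging over levels gives
\[
\sum_\ell2^{-\ell-1}P_\ell\le\frac{36}{128}\sum_\ell2^{-\ell-1}R_\ell .
\]
The profit conditional on $k$ is thus at least $\frac12\sum_\ell2^{-\ell-1}R_\ell\ge R_0/4\ge0$. This proves (i).

\textit{The lower bound on profit.} In (ii) we have $\Phi_0\ge16zf$, so $R_0\ge(\frac34)^k\cdot\frac23f\sqrt z$. The draw of this value of $k$ alone contributes at least
\[
\tfrac13\bigl(\tfrac34\bigr)^k\cdot\tfrac14R_0\ge\bigl(\tfrac9{16}\bigr)^k\frac{f\sqrt z}{18}\ge2^{-k}\frac{f\sqrt z}{18}.
\]

\textit{A single large buyer.} In (iii), the draw $k=1$, $\ell=0$ has probability $1/8$. By Markov's inequality, $c(I)\le f/256$ with probability at least $1/2$. Then $\Phi_0\ge e^{-1/2}u_i(I)\ge u_i(I)/2\ge4f$, and the expected delivered value is $G_0(\Phi_0)\Phi_0\ge u_i(I)/4$.
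\end{proof}

\section{The guarded auction}\label{sec:guard}

For a set $S$ of buyers, a cap $a>0$, and a multiplier $\lambda\ge0$, define
\[
Z(S;a,\lambda)=\max_x\sum_{i\in S}\bigl[\min\{u_i(x_i),a\}-\lambda\,p(x_i)\bigr].
\]
The guarded auction runs on a set $A$ of buyers. Its parameters are $F>0$, a cap $0<a\le F/8$, and a threshold $\theta\ge F/4$. Put
\begin{equation}\label{eq:params}
b=2^{-15}a,\qquad m=8F/b=2^{18}F/a .
\end{equation}
Call $S\subseteq A$ \emph{safe} if
\begin{equation}\label{eq:safe}
W(S)\le4F\qquad\text{and}\qquad Z(S;a,16m)\le\theta-2a .
\end{equation}
The empty set is safe, and subsets of safe sets are safe. Let $r$ be the least number of buyers whose deletion makes $A$ safe. Let $r_i$ be the same number for $A\setminus\{i\}$. Then
\begin{equation}\label{eq:r}
r_i\le r\le r_i+1 .
\end{equation}

We compute the product auction on $A$ with parameters $m,b,\theta$ and unrestricted range, and draw $\xi$ uniformly from $[0,1]$. If $\xi\le2^{-r}$, we carry out the sellers' side: we take their items and pay them. If $\xi\le2^{-r_i-1}$, we carry out buyer $i$'s side: we charge him and deliver his bundle with probability $q$. By \eqref{eq:r}, the second event implies the first and has at least half its probability. In particular, only items that were taken are delivered.

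\begin{lemma}[the fund covers the guarded auction]\label{lem:guard}
The guarded auction is truthful. At every profile, its profit plus the profit of $\Fund(a/64)$ on $A$ is nonnegative.
\end{lemma}
\begin{proof}
\textit{Incentives.} The number $r$ does not depend on any seller's report, and $r_i$ does not depend on buyer $i$'s report. So each agent's gain is the gain in the product auction times a factor that the agent cannot influence.

\textit{Two cases.} If the product auction does not clear, Lemma~\ref{lem:fund}(i) suffices. Suppose it clears at $x^*$. Choose $R\subseteq A$ with $|R|=r$ and $A\setminus R$ safe. Let $Y$ be the sum of the $r+1$ largest values $u_i(x_i^*)$, or of all of them if there are fewer. The buyers in $R$ hold value at most $Y$, so \eqref{eq:safe} gives
\begin{equation}\label{eq:Nbound}
\theta\le N^*\le V(x^*)\le Y+4F .
\end{equation}

\textit{If $Y\le a$, the prices pay.} No buyer's value in $x^*$ exceeds the cap. Restricting $x^*$ to $A\setminus R$ therefore gives
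\[
V(x^*)-a-16m\,p(x^*)\le Z(A\setminus R;a,16m)\le\theta-2a .
\]
Since $V(x^*)\ge\theta$, we get $m\,p(x^*)\ge a/16$. By \eqref{eq:Nbound}, $N^*/\theta\le20<e^3$, and so $q=\Phi^*/N^*\ge1/20$. By Lemma~\ref{lem:product}, the buyers' expected payments are at least $2^{-r-1}a/320$, and the sellers' expected receipts are at most $2^{-r}\cdot5b$. The former is larger because $1/640>5\cdot2^{-15}$. The fund's profit is nonnegative.

\textit{If $Y>a$, the fund pays.} Write $Y=ya$ with $y>1$. By \eqref{eq:Nbound}, $N^*\le5yF$, so $\ln(N^*/\theta)\le3+\ln y$. The buyers' payments are nonnegative. By Lemma~\ref{lem:product}(ii), the deficit is at most
\begin{equation}\label{eq:deficit}
2^{-r}b\,(5+\ln y)\le2^{-r}\cdot5\cdot2^{-15}\,a\,y^{1/4}.
\end{equation}
Let $x$ be the restriction of $x^*$ to the buyers counted in $Y$. Because the auction clears,
\[
c(x)\le c(x^*)\le b\ln(N^*/\theta)\le b\,(3+\ln y).
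\]
With $f=a/64$ we have $128b/f=1/4$. Hence
\[
V(x)\,e^{-128c(x)/f}\ge e^{-3/4}\,a\,y^{3/4}\ge16f\,y^{1/2}.
\]
By Lemma~\ref{lem:fund}(ii) with $k=r+1$ and $z=y^{1/2}$, the fund's profit is at least $2^{-r}a\,y^{1/4}/2304$. This exceeds \eqref{eq:deficit}.
\end{proof}

\section{Choosing the scale}\label{sec:scale}

Put each buyer in a sample $S$ independently with probability $1/2$, and let $A=\cB\setminus S$. The parameters are computed from the reports of $S$ alone. Let $F$ be the integer power of two with $W(S)\le F<2W(S)$. For integers $s\ge0$ define
\[
a_s=2^{-18}\,8^{-s}F,\qquad \lambda_s=2^{40}\,8^s,\qquad \eta_s=2^{-5-s}F,\qquad Z_s(\cdot)=Z(\,\cdot\,;a_s,\lambda_s).
\]
Let $s\ge1$ be the first index with
\begin{equation}\label{eq:drop}
Z_{s-1}(S)-Z_s(S)\ge4\eta_s,
\end{equation}
and set
\[
a=a_s,\qquad\theta=Z_{s-1}(S)-\eta_{s-1}.
\]
The selection \emph{fails} if $W(S)=0$, if no such index exists, or if $\theta<F/4$. With $m$ as in \eqref{eq:params}, note that $\lambda_s=16m$ and $\lambda_{s-1}=2m$.

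\begin{lemma}[a sample finds the threshold]\label{lem:sample}
Suppose $W\ge2^{46}\Lambda$ and $u_i(I)\le2^{-20}W$ for every buyer. With probability at least $1/2$, the selection does not fail, $W\le4F$, the set $A$ is safe, and some allocation $x$ to $A$ has $V(x)-2m\,p(x)\ge\theta$.
\end{lemma}
\begin{proof}
\textit{The size of the sample.} Fix an optimal allocation for $\cB$. The value that it gives to $S$ has mean $W/2$ and variance at most $2^{-22}W^2$. By Chebyshev's inequality, $W(S)\ge W/4$ except with probability $2^{-18}$. In that event $F$ is one of the three powers of two in $[W/4,2W)$.

\textit{The two halves agree.} Fix one of these three values of $F$ and an index $s\ge0$. For a function of independent fair bits, the Efron--Stein inequality \cite[Theorem 3.1]{blm13} reads
\[
\operatorname{Var}Z_s(S)\le\frac12\,\E\sum_{i\in S}\bigl(Z_s(S)-Z_s(S\setminus\{i\})\bigr)^2 .
\]
In an allocation attaining $Z_s(S)$, every buyer's term lies in $[0,a_s]$, and the terms sum to at most $W$. Deleting a buyer lowers $Z_s(S)$ by at most his term. So the variance is at most $a_sW/2$.

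The sets $S$ and $A$ have the same distribution. Hence $Z_s(S)-Z_s(A)$ has mean zero and variance at most $2a_sW\le8a_sF$. It exceeds $\eta_s$ in absolute value with probability at most $8a_sF/\eta_s^2=2^{-5-s}$. The sum over all $s\ge0$ and the three values of $F$ is $3/16$. So with probability at least $1/2$, the selected $F$ satisfies $W\le4F$ and
\begin{equation}\label{eq:agree}
|Z_s(S)-Z_s(A)|\le\eta_s\qquad\text{for all }s\ge0 .
\end{equation}
We assume this event from now on.

\textit{The drop occurs early.} No buyer's value exceeds $2^{-20}W\le a_0$, and $\lambda_0\Lambda\le2^{-6}W\le F/16$. Thus
\[
Z_0(S)\ge W(S)-\lambda_0\Lambda>7F/16 .
\]
The right sides of \eqref{eq:drop} sum to $F/8$ over all $s\ge1$, whereas $Z_s(S)\le|S|\,a_s\to0$. So \eqref{eq:drop} holds at some index. At the first such index $Z_{s-1}(S)>5F/16$, and therefore $\theta>9F/32>F/4$.

\textit{The threshold lies inside the drop.} We have $W(A)\le W\le4F$. By \eqref{eq:agree}, \eqref{eq:drop}, and $\eta_{s-1}=2\eta_s$,
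\[
Z_s(A)\le Z_{s-1}(S)-3\eta_s=\theta-\eta_s\le\theta-2a .
\]
So $A$ is safe. Also $Z_{s-1}(A)\ge\theta$ by \eqref{eq:agree}. An allocation attaining $Z_{s-1}(A)$ has $V(x)-2m\,p(x)\ge\theta$, because removing the cap only increases values.
\end{proof}

\begin{proof}[Proof of Theorem D]
\textit{The rule.} Draw $S$ and select the parameters. Then run one of the following, each with probability $1/3$:
\begin{enumerate}
\item the guarded auction on $A$;
\item $\Fund(a/64)$ on $A$;
\item $\Fund(2^9\Lambda)$ on all buyers.
\end{enumerate}
If the selection fails, the first two branches do nothing.

\textit{Incentives and budget.} A sampled buyer neither receives nor pays anything in the first two branches. No other agent influences their parameters. So the rule is truthful. For each sample, the profits of the first two branches have a nonnegative sum by Lemma~\ref{lem:guard}. The third branch is self-financing by Lemma~\ref{lem:fund}(i).

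\textit{Delivered value.} We may assume $W\ge2^{46}\Lambda$. If some buyer has $u_i(I)>2^{-20}W$, then Lemma~\ref{lem:fund}(iii) applies to the third branch. The rule then delivers at least $2^{-20}W/192\ge2^{-28}W$.

Otherwise condition on a sample as in Lemma~\ref{lem:sample}, and let $x$ be the allocation given there. It does not depend on the costs. By Markov's inequality, $c(x)\le2p(x)$ with probability at least $1/2$. Since $0<N(x)\le4F$ and $m=8F/b$, in that event
\[
\Phi(x)\ge N(x)\Bigl(1-\frac{2p(x)}b\Bigr)\ge N(x)-m\,p(x)\ge\theta .
\]
So the product auction clears. As $A$ is safe, every $r_i$ is zero, and the guarded auction delivers expected value
\[
\tfrac12\,q\,V(x^*)\ge\theta/2\ge F/8\ge W/32 .
\]
Multiplying by the probabilities of the sample, the costs, and the branch leaves $W/384$.
\end{proof}

\section{The constant welfare guarantee}\label{sec:main}

\begin{thmA}[Constant welfare guarantee]
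For every exchange with independent admissible valuations, there is a DSIC, ex-post IR, strongly budget-balanced mechanism with
\[
\ALG\ge2^{-51}\,\OPT .
\]
It depends on the priors only through the numbers $p_e$ of \eqref{eq:p}. In particular, this holds for all submodular exchanges, and for all two-sided markets with XOS sellers and subadditive buyers.
\end{thmA}
\begin{proof}
Summing the participation constraints shows that any ex-post IR, strongly budget-balanced mechanism has $\ALG\ge M$. Let $(O_i)$ be a first-best partition and put $D_i=O_i\setminus E_i$. Monotonicity gives
\begin{equation}\label{eq:optsplit}
\E\sum_iu_i(D_i)\ge\OPT-M .
\end{equation}

\textit{The mechanism for $n\ge3$.} Choose a uniformly random agent $z$ as the \emph{sink} and ignore her report. Make every other agent a buyer or a seller by an independent fair coin. Buyers keep their endowments. Run the rule of Theorem D on the sellers' items with $\Lambda=M$, the reported costs $c_j$, and the thinned valuations $\tilde u_i$ of Lemma~\ref{lem:thin}. Thin each delivered bundle as in that lemma, so that $\tilde u_i$ is the buyer's actual expected value for it.

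Given the roles and the reports, charge each buyer and seller the expectation of that agent's payment under the rule. The sink receives all discarded items and the sum of these payments, which is nonnegative. Payments now sum to zero in every realization. The expected gains of buyers and sellers are those of the rule, and the sink can only gain. So the mechanism is DSIC and ex-post IR.

\textit{Random roles keep a constant fraction.} Fix the valuations and an agent $i$. With probability at least $2/3$ we have $z\ne i$. For two distinct agents $z,z'\neq i$, subadditivity gives
\[
u_i(D_i\setminus E_z)+u_i(D_i\setminus E_{z'})\ge u_i(D_i).
\]
So, given $z\ne i$, deleting the sink's items keeps at least half of $u_i(D_i)$ on average. Agent $i$ is then a buyer with probability $1/2$. Among the remaining agents, the set of sellers has the same distribution as its complement. By subadditivity, restricting to the sellers' items again keeps at least half on average. Thinning keeps another half. The buyers' optimum $W$ in the broker's problem therefore satisfies, by \eqref{eq:optsplit},
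\[
\E W\ge(\OPT-M)/24 .
\]

\textit{Welfare.} Condition on the roles and the buyers' valuations. By independence and \eqref{eq:p}, the costs satisfy the hypothesis of Theorem D. Welfare is at least the delivered value, so $\ALG\ge2^{-28}(\E W-2^{46}M)$. With $\ALG\ge M$, this gives
\[
\OPT\le M+24\bigl(2^{28}\ALG+2^{46}M\bigr)\le2^{51}\ALG .
\]

\textit{Two agents.} Choose a uniformly random agent $j$ and post the price $2p(E_j)$ for her whole endowment. Trade occurs if both agents accept. Agent $j$ accepts with probability at least $1/2$, independently of the other agent $i$. Summing over the two choices of $j$ and using \eqref{eq:optsplit},
\[
\ALG\ge\frac14\sum_j\bigl[\E\,u_i(E_j)-2p(E_j)\bigr]\ge\frac{\OPT-3M}4 .
\]
With $\ALG\ge M$, this gives $\OPT\le7\,\ALG$.
\end{proof}

\section{Expected budget balance}\label{sec:expected}

When deficits at some profiles may be offset by surpluses at others, the search for a drop is all that is needed.

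\begin{thmB}[A deterministic mechanism]
Every two-sided market with independent XOS buyers and sellers has a deterministic, DSIC, ex-post IR mechanism whose profit is nonnegative in expectation over the valuations, and for which
\[
\ALG\ge\max\Bigl\{\frac1{28},\ 1-8\sqrt{M/\OPT}\Bigr\}\,\OPT .
\]
\end{thmB}
\begin{proof}
Raise the numbers $p_e$ so that all are positive and $p(I)=1.01M$. Define
\[
\Psi(\lambda)=\E\max_x\,[V(x)-\lambda p(x)].
\]
Then $\Psi(0)\ge\OPT-M$, and $\Psi(\lambda)\to0$ as $\lambda\to\infty$ by dominated convergence.

\textit{Weighted VCG.} For $w>6$, choose $x^*$ to maximize $V(x)-w\,p(x)-w\,c(x)$. Let $\Omega$ be the maximum, and let $\Omega_{-i},\Omega_{-j}$ be the maxima without buyer $i$ and without the items of seller $j$. Buyer $i$ pays $u_i(x_i^*)-\Omega+\Omega_{-i}$. Seller $j$ receives $c_j(x^*)+(\Omega-\Omega_{-j})/w$. This affine maximizer is DSIC and ex-post IR.

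Deleting a buyer's bundle from $x^*$ shows that he pays at least $w\,p(x_i^*)$. Deleting each seller's items in turn and using \eqref{eq:star} shows that the sellers receive at most $[V(x^*)-w\,p(x^*)]/w$ in total.

\textit{The budget.} Put $D=\E[V(x^*)-w\,p(x^*)]$. An allocation that attains the maximum in $\Psi(2w)$ can be chosen independently of the costs, so \eqref{eq:p} gives $D\ge\E\,\Omega\ge\Psi(2w)$. Also $\Psi(4w)\ge D-3w\,\E\,p(x^*)$. The expected profit is therefore at least $(D-\Psi(4w))/3-D/w$. This is nonnegative whenever
\begin{equation}\label{eq:wdrop}
\Psi(4w)\le(1-3/w)\,\Psi(2w).
\end{equation}

\textit{Choosing the weight.} Fix $w_0>6$, and take the first $w$ among $w_0,2w_0,4w_0,\dots$ that satisfies \eqref{eq:wdrop}. We have $\prod_{\ell\ge0}(1-3/(2^\ell w_0))\ge1-6/w_0>0$. Such a $w$ exists, since otherwise $\Psi$ would stay bounded away from zero. The same product bound gives
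\[
\ALG\ge D\ge\Psi(2w)\ge\Bigl(1-\frac6{w_0}\Bigr)\Psi(2w_0)\ge\Bigl(1-\frac6{w_0}\Bigr)\bigl(\OPT-M-2.02\,w_0M\bigr).
\]
Participation and nonnegative expected profit give $\ALG\ge M$. With $w_0=12$ we get $\OPT\le2\,\ALG+25.24M\le28\,\ALG$. If $\sigma=\sqrt{M/\OPT}<1/8$, the choice $w_0=\sqrt3/\sigma$ gives $\ALG/\OPT\ge1-7\sigma-\sigma^2\ge1-8\sigma$. We use the better of the two choices.
\end{proof}

\section{Subadditive sellers}\label{sec:subadditive}

A subadditive seller can lose half her value by giving up any one item. Trade is then a public good for the buyers, and the argument below follows the logic of Mailath and Postlewaite \cite{mp90}.

\begin{thmC}[The logarithm is necessary]
Let $t=4^L$ with an integer $L\ge1$. There is a market with one subadditive seller of $t$ items and $t$ independent additive buyers in which every Bayesian incentive compatible, interim IR mechanism with no expected deficit has
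\[
\ALG\le\frac{20}{4+\log_2t}\,\OPT .
\]
\end{thmC}
\begin{proof}
\textit{The market.} The seller values $I$ at $4t$ and every nonempty proper subset at $2t$. Buyer $i$ values only item $i$. His value $X_i\in\{1,2,4,\dots,2^L\}$ has $\Pr[X_i\ge2^\ell]=2^{-\ell}$. Thus $\OPT\ge t(1+L/2)$. Let $H$ be the event that the seller gives up some item. Her participation requires expected receipts of at least $2t\Pr[H]$.

\textit{Revenue.} Let $y_\ell$ be the probability that buyer $i$ receives his item when $X_i=2^\ell$, and let $U_\ell$ be his interim utility. The constraints give $U_0\ge0$ and $U_{\ell+1}\ge U_\ell+2^\ell y_\ell$. So his expected utility is at least $\frac12\sum_{\ell<L}y_\ell$. His expected value is $\frac12\sum_{\ell<L}y_\ell+y_L$. He therefore pays at most
\[
y_L\le2^L\Pr[X_i=2^L\text{ and }H].
\]
Total revenue is thus at most $\E[Q\mathbf1_H]$, where $Q=2^L\,|\{i:X_i=2^L\}|$.

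\textit{Trade is rare.} The variable $Q$ has mean $t$ and variance at most $t^{3/2}$. The budget constraint and the Cauchy--Schwarz inequality give
\[
2t\Pr[H]\le\E[Q\mathbf1_H]\le t\Pr[H]+t^{3/4}\sqrt{\Pr[H]} .
\]
Hence $\Pr[H]\le t^{-1/2}$. The buyers' total value never exceeds $t^{3/2}$, so
\[
\ALG\le4t+t^{3/2}\Pr[H]\le5t.\qedhere
\]
\end{proof}

\section{Related work}

\paragraph{Bilateral welfare.}
The fixed-price guarantee of \cite{bd14} was improved in a sequence of papers that includes \cite{cw23,lrw23}. Its exact value was found by Lin et al.\ \cite{lin26} and by Jiang, Gao, and Cai \cite{jgc26}. The former also show that two units with submodular valuations are strictly harder than one for a common price, in the multi-unit model of \cite{ggk19}. With Bayesian incentives, Liu, Qin, and Wang \cite{lqw26} determine the second-best welfare ratio, about $0.888$, in bilateral and matching markets. Our question is whether any constant remains when items differ and many agents have combinatorial preferences.

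\paragraph{Exchanges and two-sided markets.}
The closest papers are \cite{bd14,cgk17,bk21}, described in the introduction. D\"utting et al.\ \cite{dfl21} give constant guarantees from one sample per seller, including for subadditive buyers and sellers of one item each. The mechanisms of \cite{cgk17,bk21} move money only between trading partners. Ours does not have this stronger property, because it uses a sink. Bergemann et al.\ \cite{bcw26} show that Bayesian mechanisms obtain half of the first-best gains from trade in multidimensional markets where values add up over executed trades.

\paragraph{Limits of dominant strategies.}
Theorem A uses independence and measures welfare, and neither choice can be dropped. Already for one item and two traders, no constant welfare guarantee is possible with correlated values \cite{ds24}. Babaioff, Nisan, and Shaulker \cite{bns26} extend this to randomized mechanisms that may burn money. They also rule out a constant fraction of the gains from trade for such mechanisms with independent values.

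\paragraph{Cancellation as an incentive tool.}
Besides \cite{cgg13}, the recent reduction of Cembrano et al.\ \cite{ckk26} is close in spirit to our guard. In a setting without money, it makes a mechanism exactly strategyproof when manipulation gains at most a bounded factor. In our setting a cancelled delivery still has to be paid for, which is why the fund is needed.

\section{Open questions}

What is the best constant for submodular exchanges? Our lower bound is surely far from it. Can a constant be reached by a universally truthful mechanism with no deficit, or with participation and budget balance both holding in every realization? The product auction sometimes takes items that it does not deliver, so it does not meet either standard. Theorem A also leaves open general XOS exchanges, in which an agent's own endowment can make other items complementary for him and \eqref{eq:star} fails. Finally, how much of the guarantee can be obtained with polynomial communication?

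\section*{AI disclosure}
This manuscript was produced by an AI model. All proofs are analytic, and none has been machine checked.

\end{document}
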